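\documentclass[a4paper,12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\nd}[1]{\|#1\|_{[\delta]}}

\begin{document}

\title{Uniform Lasota--Yorke inequalities for discretized transfer operators with application to Ulam's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
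We prove that a Lasota--Yorke inequality for a transfer operator, on the space of functions of bounded variation or on a fractional analogue, is inherited by its Ulam discretizations, uniformly in the mesh. This holds in any dimension, for any contraction rate, and for cells of any shape containing a ball of radius comparable to the mesh.

We deduce that the stationary densities of the Ulam matrices approach invariant densities in $L^1$, at the optimal rate $\delta\log(1/\delta)$ in the bounded variation case, and that the eigenvalues near the unit circle converge with their multiplicities.

As an application, we prove Ulam's conjecture in any dimension for all piecewise affine expanding maps of a polyhedron, and for piecewise $C^{1,\alpha}$ expanding maps whose complexity grows more slowly than their expansion. Neither strong expansion nor a Markov structure is required. An example shows that convergence can fail if the cells have very different sizes.
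\end{abstract}

\section{Introduction}
\label{sec:intro}

Ulam's method is a standard way of computing the invariant density of a map $T$. One cuts the phase space into small cells, forms the stochastic matrix
\begin{equation}
\label{eq:matrix}
p_{AA'}=\frac{|A\cap T^{-1}A'|}{|A|},
\end{equation}
where $|\cdot|$ is the Lebesgue measure, and reads a stationary vector of this matrix as a step function. Ulam~\cite{Ulam} conjectured in 1960 that these step functions converge in $L^1$ to the invariant density of $T$ as the mesh goes to zero. The conjecture has mostly been studied for piecewise expanding maps. To our knowledge it has remained open for this class in dimension two and higher, even for piecewise affine maps and uniform grids.

Our first aim is to remove the obstruction met by the usual proofs. Let $\cL$ be the transfer operator of $T$ and let $\Pi$ be the operator of averaging over cells, so that~\eqref{eq:matrix} is the matrix of $\Pi\cL$. Invariant densities are usually obtained from a Lasota--Yorke inequality~\cite{LasotaYorke}, which says that a high iterate of $\cL$ contracts the variation, up to a term of lower order. The operator $\Pi$ may multiply the variation by a constant larger than one, and it acts at every step. It is therefore unclear whether $(\Pi\cL)^n$ retains any contraction. We show that it always does.

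Our second aim is to deduce Ulam's conjecture, with a rate, for multidimensional piecewise expanding maps. The assumptions on the map are those under which Cowieson~\cite{Cowieson2000,Cowieson2002} and Tsujii~\cite{Tsujii} constructed invariant densities, with less smoothness in the first case.

\medskip

The first positive answer is due to Li~\cite{Li}, for piecewise $C^2$ interval maps with $\inf|T'|>2$. Keller~\cite{Keller} obtained the error bound $O(\delta\log(1/\delta))$ for a mesh $\delta$, and Bose and Murray~\cite{BoseMurray} showed that it cannot be improved. Keller also observed that invariant densities can be unstable under small perturbations when the map has a periodic turning point, so that the restriction on the slope is not removed by a general perturbation argument. The work closest to ours is that of Blank and Keller~\cite{BlankKeller97}. They proved the conjecture for piecewise expanding interval maps without this restriction, using a one-dimensional random walk argument to exclude traps near such points. In higher dimension, convergence is known for Jab\l o\'nski maps~\cite{BoyarskyLou}, for smooth systems when the cells form a Markov partition~\cite{Froyland}, and for maps which expand enough in a single step to compensate for the norm of $\Pi$~\cite{DingZhou}. The perturbation theory of Keller and Liverani~\cite{KellerLiverani} gives the stability of isolated eigenvalues, but takes a uniform Lasota--Yorke inequality as a hypothesis. One can enforce this hypothesis by discretizing a high iterate $T^m$. This produces the matrix of $\Pi\cL^m$, which is not a power of Ulam's matrix.

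Our first main result, Theorem~\ref{thm:LY}, is the uniform Lasota--Yorke inequality for $\Pi\cL$. It rests on positivity. Over any fixed number of steps, the exact evolution of a bump function is dominated, up to a small error in $L^1$, by a constant multiple of its discretized evolution. Hence a fixed fraction of the mass of each cell follows the exact dynamics until it has become regular at a scale much larger than the mesh. From then on, the discretization errors are controlled by a geometric series. We turn these two facts into a contraction by tuning a weight in the norm, as Hairer and Mattingly~\cite{HairerMattingly} do to combine a drift condition with a Doeblin minorization. The argument uses no information on the singularities of $T$.

Our second main result describes the consequences for the spectrum. Every stationary density of the Ulam matrix is close to an invariant density of $T$, with an explicit rate (Theorem~\ref{thm:density}), and there are no spurious eigenvalues near the unit circle (Theorem~\ref{thm:spectrum}). Here we adapt the arguments of~\cite{Keller,KellerLiverani} to a norm that depends on the mesh.

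We end with Ulam's conjecture itself (Corollaries~\ref{cor:smooth} and~\ref{cor:affine}). Our results concern uniformly expanding dynamics. They do not cover hyperbolic maps or maps with critical points.

\medskip

Section~\ref{sec:LY} contains the uniform Lasota--Yorke inequality. Invariant densities and eigenvalues are studied in Section~\ref{sec:conv}. Section~\ref{sec:appli} is devoted to piecewise expanding maps, and to an example on the role of the assumption made on the cells.

\section{Uniform Lasota--Yorke inequality by domination}
\label{sec:LY}

In this section we show that a Lasota--Yorke inequality passes from a Markov operator to its discretizations.

Let $X\subset\R^d$ be a bounded Borel set of positive measure. Functions on $X$ are complex valued and are extended by zero to $\R^d$. We write $\|\cdot\|_1$ for the norm of $L^1(\R^d)$ and set
\[
\omega(f,r):=\sup_{|y|\leq r}\|f(\cdot+y)-f\|_1 .
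\]
A \emph{density} is a non-negative function with integral one. Let $\cL$ be a \emph{Markov operator} on $L^1(X)$, that is, a positive linear operator which preserves the integral. Such an operator is a contraction of $L^1(X)$. The main example is the transfer operator of a non-singular map $T:X\to X$, defined by $\int_A\cL f=\int_{T^{-1}A}f$ for all Borel sets $A$.

\medskip\noindent\textbf{Assumption (H).} There exist $s\in(0,1]$, $\theta\in(0,1)$, $C_0\geq1$ and a Banach space $(\cB,\|\cdot\|)$ contained in $L^1(X)$ with the following properties.
\begin{itemize}
\item[(H1)] \textit{(Regularity).} For all $f\in\cB$ and $r>0$, we have $\|f\|_1\leq\|f\|$ and $\omega(f,r)\leq C_0r^s\|f\|$.
\item[(H2)] \textit{(Bump functions).} For each open ball of radius $r\leq1$ contained in $X$, there is a density $\varphi\in\cB$ which vanishes outside this ball and satisfies $\|\varphi\|\leq C_0r^{-s}$.
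\item[(H3)] \textit{(Lasota--Yorke inequality).} We have $\cL\cB\subset\cB$ and
\[
\|\cL^nf\|\leq C_0\theta^n\|f\|+C_0\|f\|_1,\quad\forall n\geq0,\ f\in\cB .
\]
\end{itemize}

\begin{remark}
\label{rem:BV}
Let $\Var f$ be the total mass of the distributional gradient of $f$ on $\R^d$, and let $BV$ be the space of those $f\in L^1(X)$ for which $\|f\|:=\|f\|_1+\Var f$ is finite. We refer to~\cite{AFP} for its basic properties. It satisfies (H1) and (H2) with $s=1$, because $\omega(f,r)\leq r\Var f$ and the uniform density on a ball of radius $r$ has variation $d/r$. For this space, (H) is just the classical Lasota--Yorke inequality.

In general, (H3) holds as soon as $\cL$ is bounded on $\cB$ and $\|\cL^mf\|\leq\theta_0\|f\|+C\|f\|_1$ for some $m\geq1$ and $\theta_0<1$, as one sees by iterating.
\end{remark}

\begin{definition}
\label{def:partition}
Let $\delta,a\in(0,1]$. A \emph{$(\delta,a)$-partition} is a finite partition of $X$ into Borel sets, called cells, each of which has diameter at most $\delta$ and contains an open ball of radius $a\delta$.
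\end{definition}

The parameter $a$ is fixed throughout. Given a $(\delta,a)$-partition, we set
\[
\chi_A:=\frac{\one_A}{|A|},\qquad \Pi f:=\sum_A\Big(\int_Af\Big)\chi_A,\qquad \cL_\delta:=\Pi\cL .
\]
Then $\cL_\delta$ is a Markov operator of finite rank. When $\cL$ is the transfer operator of $T$, we have $\cL_\delta\chi_A=\sum_{A'}p_{AA'}\chi_{A'}$, with $p$ as in~\eqref{eq:matrix}. Step functions need not belong to $\cB$, so we measure regularity with the $K$-functional of interpolation theory,
\[
\nd f:=\inf\big\{\|f_0\|+\delta^{-s}\|f_1\|_1:\ f=f_0+f_1,\ f_0\in\cB,\ f_1\in L^1(X)\big\}.
\]
This is a norm on $L^1(X)$. It satisfies $\|f\|_1\leq\nd f\leq\delta^{-s}\|f\|_1$, and $\nd f\leq\|f\|$ when $f\in\cB$.

\begin{theorem}
\label{thm:LY}
Under Assumption~(H), there exist $\kappa\in[\theta,1)$ and $C>0$, depending only on $d,a,s,\theta$ and $C_0$, such that, for every $\delta\in(0,1]$ and every $(\delta,a)$-partition,
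\begin{equation}
\label{eq:LY}
\nd{\cL_\delta^nf}\leq C\kappa^n\nd f+C\|f\|_1,\quad\forall n\geq0,\ f\in L^1(X).
\end{equation}
\end{theorem}

On uniform grids, this is the inequality required in~\cite{KellerLiverani}.

\begin{corollary}
\label{cor:grid}
Assume that $X=[0,1)^d$ and that (H3) holds on $\cB=BV$. There exist $\kappa<1$ and $C>0$ such that, for every integer $q\geq\sqrt d$, the partition into cubes of side $1/q$ satisfies
\[
\|(\Pi\cL)^nf\|\leq C\kappa^n\|f\|+C\|f\|_1,\quad\forall n\geq0,\ f\in BV.
\]
\end{corollary}

\begin{remark}
The proof gives a constant $\kappa$ which is explicit but very close to $1$. We do not claim that it can be taken close to $\theta$. See~\cite{BlankKeller98} for examples of unstable isolated eigenvalues.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:LY}]
All constants in this proof depend only on $d,a,s,\theta$ and $C_0$, unless stated otherwise. There are four steps. The first bounds the discretization error for regular functions, and the second establishes the domination property. The third deduces a contraction for irregular functions, and the fourth combines the two estimates.

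\medskip\noindent\textit{Step 1. Regular functions.} Write $B_r$ for the ball of radius $r$ centred at the origin. For each cell $A$ and each $f\in L^1(X)$,
\begin{align*}
\int_A|\Pi f-f|&\leq\frac1{|A|}\int_A\int_A|f(x')-f(x)|\,\mathrm dx'\,\mathrm dx\\
&\leq\frac1{|B_{a\delta}|}\int_{B_\delta}\int_A|f(x+y)-f(x)|\,\mathrm dx\,\mathrm dy .
\end{align*}
Summing over $A$ gives $\|\Pi f-f\|_1\leq a^{-d}\omega(f,\delta)$. Moreover,
\[
\cL_\delta^n-\cL^n=\sum_{k=1}^n\cL_\delta^{n-k}(\Pi-I)\cL^k .
\]
Since $\cL_\delta$ is a contraction of $L^1$, Assumptions (H1) and (H3) yield
\begin{equation}
\label{eq:error}
\|\cL_\delta^nf-\cL^nf\|_1\leq C_1\delta^s\big(\|f\|+n\|f\|_1\big),\quad\forall n\geq0,\ f\in\cB,
\end{equation}
where $C_1:=a^{-d}C_0^2/(1-\theta)\geq1$. It is essential that the coefficient of $\|f\|$ does not depend on $n$.

\medskip\noindent\textit{Step 2. Domination.} Set $M:=C_0a^{-s}\geq 1$.

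\begin{lemma}
\label{lem:dom}
For all $n\geq0$ and $\varepsilon>0$ there exists $K\geq1$, depending only on $n,\varepsilon,d,a,s$ and $C_0$, with the following property. If $\varphi\in\cB$ is a density with $\|\varphi\|\leq M\delta^{-s}$, then
\[
\cL^n\varphi\leq K\,\cL_\delta^n\Pi\varphi+e
\]
for some function $e\geq0$ with $\|e\|_1\leq\varepsilon$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:dom}]
We first show that, for every density $f$, every $K\geq1$ and every $t\in(0,1]$,
\begin{equation}
\label{eq:onestep}
\|(f-K\Pi f)_+\|_1\leq\omega(f,t\delta)+\frac{(2/t)^d}{K}.
\end{equation}
Let $D:=\{f>K\Pi f\}$. By Markov's inequality, $|D\cap A|\leq|A|/K$ for each cell $A$. This also holds when $\int_Af=0$, since $D\cap A$ is then negligible. For any $x\in\R^d$, the cells which meet $x+B_{t\delta}$ are contained in $x+B_{2\delta}$. Hence
\[
|D\cap(x+B_{t\delta})|\leq|B_{2\delta}|/K .
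\]
If $\psi$ is the uniform density on $B_{t\delta}$, this reads $\one_D*\psi\leq(2/t)^d/K$. Therefore
\[
\|(f-K\Pi f)_+\|_1\leq\int_Df\leq\|f-f*\psi\|_1+\int f\,(\one_D*\psi),
\]
which proves~\eqref{eq:onestep}.

By (H1) and (H3), we have $\|\cL^n\varphi\|\leq2C_0M\delta^{-s}$, so that $\omega(\cL^n\varphi,t\delta)\leq2C_0^2Mt^s$. We apply~\eqref{eq:onestep} to $\cL^n\varphi$, choosing first $t$ small and then $K=K'$ large, both independently of $\delta$ and $\varphi$. This gives
\[
\cL^n\varphi\leq K'\,\Pi\cL^n\varphi+e',\quad\text{with }e'\geq0\text{ and }\|e'\|_1\leq\varepsilon/2 .
\]
The case $n=0$ follows. For $n\geq1$ we argue by induction. The statement at rank $n-1$, with $\varepsilon/(2K')$ in place of $\varepsilon$, provides a constant $K''$ and a function $e''$. Since $\Pi\cL^n\varphi=\cL_\delta\cL^{n-1}\varphi$ and $\cL_\delta$ is positive,
\[
\cL^n\varphi\leq K'K''\cL_\delta^n\Pi\varphi+K'\cL_\delta e''+e'.
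\]
The last two terms are non-negative and have total mass at most $\varepsilon$.
\end{proof}

\noindent\textit{Step 3. Irregular functions.} Let $b:=1/(4C_1)$ and define the norm
\[
N(f):=\inf\big\{\|f_0\|+b\,\delta^{-s}\|f_1\|_1:\ f=f_0+f_1,\ f_0\in\cB\big\},
\]
so that $b\nd f\leq N(f)\leq\nd f$. Fix $n\geq0$ such that $C_0M\theta^n\leq b/4$, and let $K$ be given by Lemma~\ref{lem:dom} for this $n$ and $\varepsilon=1/4$.

Let $A$ be a cell. By (H2), there is a density $\varphi$ which vanishes outside $A$ and satisfies $\|\varphi\|\leq M\delta^{-s}$. In particular $\Pi\varphi=\chi_A$. The real function
\[
v:=\cL_\delta^n\chi_A-K^{-1}\cL^n\varphi
\]
has integral $1-1/K$, and its negative part has mass at most $1/(4K)$ by Lemma~\ref{lem:dom}. Thus
\[
\|v\|_1=\int v+2\|v_-\|_1\leq1-\frac1{2K}.
\]
We use the decomposition $\cL_\delta^n\chi_A=K^{-1}\cL^n\varphi+v$, together with (H3) and the choice of $n$, and obtain
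\[
N(\cL_\delta^n\chi_A)\leq\frac{b\,\delta^{-s}}{4K}+C_0+b\,\delta^{-s}\Big(1-\frac1{2K}\Big)
=\Big(1-\frac1{4K}\Big)b\,\delta^{-s}+C_0 .
\]
For any $f_1\in L^1(X)$, we have $\cL_\delta f_1=\sum_Ac_A\chi_A$ with $\sum_A|c_A|\leq\|f_1\|_1$. Setting $m:=n+1$, we deduce that
\begin{equation}
\label{eq:rough}
N(\cL_\delta^mf_1)\leq\Big(1-\frac1{4K}\Big)b\,\delta^{-s}\|f_1\|_1+C_0\|f_1\|_1 .
\end{equation}

\medskip\noindent\textit{Step 4. Conclusion.} For $f_0\in\cB$, inequality~\eqref{eq:error}, Assumption (H3) and the bound $C_0\theta^m\leq1/4$ give
\begin{equation}
\label{eq:smooth}
N(\cL_\delta^mf_0)\leq\|\cL^mf_0\|+\frac14\big(\|f_0\|+m\|f_0\|_1\big)\leq\frac12\|f_0\|+(C_0+m)\|f_0\|_1 .
\end{equation}
Define $\delta_0$ by $2(C_0+m)=b\,\delta_0^{-s}/(8K)$. If $\delta>\delta_0$, then~\eqref{eq:LY} follows from $\nd{\cL_\delta^kf}\leq\delta_0^{-s}\|f\|_1$, which holds for all $k$.

Assume now that $\delta\leq\delta_0$ and let $f=f_0+f_1$ with $f_0\in\cB$. Adding~\eqref{eq:rough} and~\eqref{eq:smooth} and using $\|f_0\|_1\leq\|f\|_1+\|f_1\|_1$, we get
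\[
N(\cL_\delta^mf)\leq\frac12\|f_0\|+\Big(1-\frac1{8K}\Big)b\,\delta^{-s}\|f_1\|_1+(C_0+m)\|f\|_1 .
\]
We take the infimum over all decompositions and iterate. For all $k\geq0$, this yields
\[
N(\cL_\delta^{km}f)\leq\Big(1-\frac1{8K}\Big)^kN(f)+8K(C_0+m)\|f\|_1 .
\]
Finally, \eqref{eq:error} and (H3) show that $\nd{\cL_\delta^jf}\leq(2C_0+mC_1)\nd f$ for $0\leq j<m$. Hence~\eqref{eq:LY} holds with $\kappa:=\max\{\theta,(1-1/(8K))^{1/m}\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:grid}]
The cubes form a $(\delta,a)$-partition with $\delta=\sqrt d/q$ and $a=1/(2\sqrt d)$. Let $(\mathbf e_i)$ be the canonical basis of $\R^d$. If $u=u_0+u_1$ is constant on each cube, then
\[
\Var u=q\sum_{i=1}^d\|u(\cdot+\mathbf e_i/q)-u\|_1\leq d\,\big(\Var u_0+2q\|u_1\|_1\big).
\]
Hence $\|u\|\leq(1+2d^{3/2})\nd u$. For $n\geq1$, we apply this to $u=\cL_\delta^nf$ and conclude by Theorem~\ref{thm:LY}.
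\end{proof}

\section{Convergence of invariant densities and of eigenvalues}
\label{sec:conv}

We now use Theorem~\ref{thm:LY} to compare the fixed points and the eigenvalues of $\cL_\delta$ with those of $\cL$. Assumption~(H) is in force. The letter $C$ denotes constants which may change from line to line and may depend on $\cL$ and $a$, but not on $\delta$ or on the partition.

Two facts are used in both subsections. First, by (H1) and the Kolmogorov--Riesz theorem, the unit ball of $\cB$ is relatively compact in $L^1(X)$. Hennion's theorem~\cite{Hennion} states that, for an operator bounded on both spaces, this compactness and (H3) bound the essential spectral radius on $\cB$ by $\theta$. So the spectrum $\sigma(\cL)$ of $\cL$ on $\cB$ consists, in $\{|z|>\theta\}$, of isolated eigenvalues of finite algebraic multiplicity. Second, \eqref{eq:error} with $n=1$ and the bound $\|(\cL_\delta-\cL)f_1\|_1\leq2\|f_1\|_1$ give
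\begin{equation}
\label{eq:close}
\|(\cL_\delta-\cL)f\|_1\leq2C_1\delta^s\nd f,\quad\forall f\in L^1(X).
\end{equation}

\subsection{Invariant densities}

The next result requires neither ergodicity nor mixing.

\begin{theorem}
\label{thm:density}
There exist $C,\delta_1>0$ such that the following holds for all $\delta\leq\delta_1$ and all $(\delta,a)$-partitions. For every density $f_\delta$ with $\cL_\delta f_\delta=f_\delta$, there is a density $h$ with $\cL h=h$ and
\begin{equation}
\label{eq:rate}
\|f_\delta-h\|_1\leq C\delta^s\log(1/\delta).
\end{equation}
In particular, if $\cL$ has a unique invariant density, then $f_\delta$ converges to it in $L^1$ as $\delta\to0$.
\end{theorem}

\begin{remark}
For $s=1$, the rate in~\eqref{eq:rate} is attained by the interval maps of~\cite{BoseMurray}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Let $E$ be the spectral projection of $\cL$ on $\cB$ at the point $1$, with $E=0$ if $1\notin\sigma(\cL)$. By (H3), $\cL$ is power bounded on $\cB$. Hence $\cL E=E$, and $\sigma(\cL)\setminus\{1\}$ is a compact subset of the closed unit disc. The map $z\mapsto(1+z)/2$ sends this set into the open unit disc. Consequently $Q:=(I+\cL)/2$ satisfies, for some $\rho<1$,
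\[
\|Q^nf-Ef\|\leq C\rho^n\|f\|,\quad\forall n\geq0,\ f\in\cB .
\]

Letting $n\to\infty$ in~\eqref{eq:LY}, we get $\nd{f_\delta}\leq C$. So $f_\delta=f_0+f_1$ with $\|f_0\|\leq C$ and $\|f_1\|_1\leq C\delta^s$. By~\eqref{eq:close}, we also have $\|Qf_\delta-f_\delta\|_1\leq C\delta^s$. Since $Q$ is a contraction of $L^1$, the function $g:=Ef_0$ satisfies
\begin{align*}
\|f_\delta-g\|_1&\leq\|f_\delta-Q^nf_\delta\|_1+\|Q^nf_1\|_1+\|Q^nf_0-Ef_0\|_1\\
&\leq C\big((n+1)\delta^s+\rho^n\big).
\end{align*}
With $n=\lceil s\log\delta/\log\rho\rceil$, this gives $\|f_\delta-g\|_1\leq C\delta^s\log(1/\delta)$ for small $\delta$. In particular, $g\neq0$ if $\delta$ is small enough.

We have $|g|=|\cL g|\leq\cL|g|$, and both sides have the same integral. Thus $h:=|g|/\|g\|_1$ is an invariant density. Since $f_\delta$ is a density, $\|f_\delta-h\|_1\leq2\|f_\delta-g\|_1$.
\end{proof}

\subsection{Eigenvalues near the unit circle}

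Let $\kappa$ be as in Theorem~\ref{thm:LY}. We write $R(z):=(z-\cL)^{-1}$, acting on $\cB$, and $R_\delta(z):=(z-\cL_\delta)^{-1}$, acting on $L^1(X)$.

\begin{theorem}
\label{thm:spectrum}
Let $r\in(\kappa,1)$ and $\eta:=s(1-\log r/\log\theta)>0$.
\begin{enumerate}[i)]
\item Let $\Gamma$ be a compact subset of $\{|z|\geq r\}\setminus\sigma(\cL)$. For $\delta$ small enough, $\cL_\delta$ has no eigenvalue in $\Gamma$ and, for a constant $C$ depending on $r$ and $\Gamma$,
\[
\|R_\delta(z)g-R(z)g\|_1\leq C\delta^\eta\|g\|,\quad\forall z\in\Gamma,\ g\in\cB .
\]
\item Let $D\subset\{|z|\geq r\}$ be a closed disc whose boundary does not meet $\sigma(\cL)$. For $\delta$ small enough, $\cL_\delta$ and the operator $\cL$ on $\cB$ have the same number of eigenvalues in $D$, counted with algebraic multiplicity.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:spectrum}]
We follow the scheme of~\cite{KellerLiverani}. The details are needed because our strong norm depends on $\delta$.

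\medskip\noindent\textit{Step 1. Resolvents.} Let $z\in\Gamma$, $f\in L^1(X)$ and $g:=(z-\cL_\delta)f$. For all $n$,
\[
f=z^{-n}\cL_\delta^nf+\sum_{k<n}z^{-k-1}\cL_\delta^kg .
\]
Since $\kappa<r$, applying~\eqref{eq:LY} with $n$ fixed and large gives
\begin{equation}
\label{eq:apriori}
\nd f\leq C\big(\|f\|_1+\nd g\big).
\end{equation}

Take any decomposition $g=g_0+g_1$ with $g_0\in\cB$, and put
\[
G:=\|g_0\|+\delta^{-s}\|g_1\|_1,\qquad S:=\nd f+G .
\]
Choose $f=f_0+f_1$ with $\|f_0\|+\delta^{-s}\|f_1\|_1\leq2\nd f$, and consider
\[
v:=(z-\cL)f_0-g_0=(\cL_\delta-\cL)f-(z-\cL)f_1+g_1 .
\]
The first expression shows that $\|v\|\leq CS$. The second one and~\eqref{eq:close} show that $\|v\|_1\leq C\delta^sS$. For all $n$,
\[
f_0-R(z)g_0=R(z)v=\sum_{k<n}z^{-k-1}\cL^kv+z^{-n}R(z)\cL^nv .
\]
By (H3), the $L^1$ norm of the right-hand side is at most $Cr^{-n}(\delta^s+\theta^n)S$. Choosing $n=\lceil s\log\delta/\log\theta\rceil$ and adding $f_1$, we obtain
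\[
\|f-R(z)g_0\|_1\leq C\delta^\eta S .
\]
Together with~\eqref{eq:apriori}, this gives $\nd f\leq C\delta^\eta\nd f+CG$. Hence $\nd f\leq CG$ for small $\delta$.

In particular $z-\cL_\delta$ is injective. It is then invertible, since $z\neq0$ and $\cL_\delta$ has finite rank. We have shown that, for all $g=g_0+g_1$,
\begin{align}
\nd{R_\delta(z)g}&\leq C\nd g,\label{eq:res1}\\
\|R_\delta(z)g-R(z)g_0\|_1&\leq C\delta^\eta\big(\|g_0\|+\delta^{-s}\|g_1\|_1\big).\label{eq:res2}
\end{align}
Taking $g_1=0$ proves \emph{i)}.

\medskip\noindent\textit{Step 2. Multiplicities.} Let $E$ and $E_\delta$ be the spectral projections of $\cL$ and $\cL_\delta$ associated with $D$. Their ranges $F$ and $F_\delta$ are finite dimensional. Integrating~\eqref{eq:res2} over $\Gamma=\partial D$, we get
\begin{equation}
\label{eq:proj}
\|E_\delta g-Eg_0\|_1\leq C\delta^\eta\big(\|g_0\|+\delta^{-s}\|g_1\|_1\big).
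\end{equation}
The norms $\|\cdot\|$ and $\|\cdot\|_1$ are equivalent on $F$, so $\|E_\delta g-g\|_1\leq C\delta^\eta\|g\|_1$ for $g\in F$. For small $\delta$, the map $E_\delta$ is thus injective on $F$, and $\dim F_\delta\geq\dim F$.

Conversely, let $g\in F_\delta$. As $0\notin D$, we have, for all $n$,
\[
g=\frac1{2\pi i}\int_{\partial D}z^{-n}R_\delta(z)\cL_\delta^ng\,\mathrm dz .
\]
By~\eqref{eq:res1} and~\eqref{eq:LY}, $\nd g\leq Cr^{-n}(\kappa^n\nd g+\|g\|_1)$. Taking $n$ fixed and large, we deduce that $\nd g\leq C\|g\|_1$. Then~\eqref{eq:proj} shows that the $L^1$ distance from $g$ to $F$ is at most $C\delta^\eta\|g\|_1$. If we had $\dim F_\delta>\dim F$, some non-zero $g\in F_\delta$ would be at distance exactly $\|g\|_1$ from $F$, by~\cite[Chapter~IV, Lemma~2.3]{Kato}. This is impossible for small $\delta$, which proves \emph{ii)}.
\end{proof}

In the mixing case, the Ulam matrices have a uniform spectral gap.

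\begin{corollary}
\label{cor:gap}
Assume that $1$ is a simple eigenvalue of $\cL$ on $\cB$ and is its only eigenvalue of modulus one. There exist $\rho<1$ and $C>0$ such that, for $\delta$ small enough, $\cL_\delta$ has a unique invariant density $f_\delta$ and
\[
\Big\|\cL_\delta^nf-f_\delta\int f\Big\|_1\leq C\rho^n\nd f,\quad\forall n\geq0,\ f\in L^1(X).
\]
In particular, the associated Markov chain on the cells has total variation mixing time $O(\log(1/\delta))$.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Choose $\rho\in(\kappa,1)$ with $\sigma(\cL)\setminus\{1\}\subset\{|z|<\rho\}$. We apply Theorem~\ref{thm:spectrum} with $r=\rho$, with a small disc $D$ centred at $1$, and with $\Gamma$ the set $\{\rho\leq|z|\leq1\}$ deprived of the interior of $D$. For small $\delta$, the operator $\cL_\delta$ has exactly one eigenvalue of modulus at least $\rho$, and it is simple. As $\cL_\delta$ is given by a stochastic matrix, this eigenvalue is $1$ and its spectral projection is $f\mapsto f_\delta\int f$. Hence
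\[
\cL_\delta^nf-f_\delta\int f=\frac1{2\pi i}\int_{|z|=\rho}z^nR_\delta(z)f\,\mathrm dz ,
\]
and~\eqref{eq:res1} gives the estimate. The last claim follows from $\nd{\chi_A}\leq\delta^{-s}$.
\end{proof}

\section{Applications to Ulam's conjecture}
\label{sec:appli}

We now take for $\cL$ the transfer operator of a piecewise expanding map $T$. The densities fixed by $\cL_\delta$ are the step functions $f_\delta=\sum_A\pi_A\chi_A$, where $\pi$ is a stationary probability vector of the matrix~\eqref{eq:matrix}. We call them the \emph{Ulam densities}. Theorem~\ref{thm:density} reduces Ulam's conjecture to Assumption~(H), which involves the map alone.

Section~\ref{sec:smooth} treats piecewise smooth maps and Section~\ref{sec:affine} piecewise affine maps. Section~\ref{sec:graded} shows that the cells cannot be arbitrary.

\subsection{Piecewise smooth expanding maps}
\label{sec:smooth}

By a \emph{wall} we mean a compact subset of an embedded $C^1$ hypersurface of $\R^d$, or a point if $d=1$.

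\begin{definition}
\label{def:pe}
Let $\alpha\in(0,1]$ and $\lambda>1$. A map $T:X\to X$ is \emph{piecewise $C^{1,\alpha}$ with expansion $\lambda$} if there are finitely many disjoint open sets $X_i\subset X$, covering $X$ up to a null set, such that
\begin{enumerate}[i)]
\item each $\partial X_i$ is covered by finitely many walls;
\item each restriction $T_{|X_i}$ extends to a $C^{1,\alpha}$ diffeomorphism $T_i$ from a neighbourhood of $\overline{X_i}$ onto its image, with $\|(DT_i)^{-1}\|\leq1/\lambda$.
\end{enumerate}
\end{definition}

The \emph{cylinders} of length $m$ are the non-empty sets
\[
Z=X_{i_0}\cap T^{-1}X_{i_1}\cap\dots\cap T^{-(m-1)}X_{i_{m-1}} .
\]
They are open, and their boundaries are covered by finitely many walls, obtained by pulling back those of \emph{i)}. The \emph{complexity} $Y_m$ is the least integer for which the boundaries of all cylinders of length $m$ can be covered by a finite family of walls, no point belonging to more than $Y_m$ of them.

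\begin{corollary}
\label{cor:smooth}
Let $T$ be piecewise $C^{1,\alpha}$ with expansion $\lambda>1$, and assume that
\begin{equation}
\label{eq:complexity}
\liminf_{m\to\infty}\lambda^{-m}Y_m=0 .
\end{equation}
Then Assumption~(H) holds with $s=\alpha$. In particular, for small $\delta$, every Ulam density of a $(\delta,a)$-partition is within $C\delta^\alpha\log(1/\delta)$ in $L^1$ of an invariant density of $T$.
\end{corollary}

\begin{remark}
If $d=1$, then $Y_m=1$ and~\eqref{eq:complexity} always holds. This includes the maps with periodic turning points studied in~\cite{BlankKeller97}. Condition~\eqref{eq:complexity} also holds for every $C^{1,\alpha}$ map of the torus with $\|(DT)^{-1}\|<1$, viewed as a map of $[0,1)^d$. Indeed, the preimages of the hyperplanes $\{x_i=j\}$, $j\in\mathbb Z$, under the iterates of a lift give $Y_m\leq d(m+1)$.

Conditions of this type are used in~\cite{Cowieson2000,Cowieson2002,Saussol} to construct invariant densities. Some condition is needed, since piecewise smooth expanding maps in higher dimension may have no invariant density at all~\cite{Buzzi}.
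\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:smooth}]
The verification of (H) uses known ideas, namely Cowieson's estimate of the variation~\cite{Cowieson2000} and the interpolation argument of Butterley~\cite{Butterley}. We give it in the form that we need.

For $f\in L^1(X)$ and $t>0$, set
\[
J(t,f):=\inf\big\{\|f-g\|_1+t\Var g:\ g\in L^1(\R^d)\big\}\leq\|f\|_1 .
\]
By smooth approximation, the infimum is unchanged if $g$ is restricted to $C_c^\infty(\R^d)$. Let $\cB$ be the Banach space of those $f\in L^1(X)$ for which
\[
\|f\|:=\|f\|_1+\sup_{t>0}t^{-\alpha}J(t,f)<\infty .
\]
For $\alpha=1$ this is $BV$ with its usual norm, by lower semicontinuity of the variation. Assumption (H1) holds because $\omega(f,r)\leq2J(r,f)$. Assumption (H2) holds because the uniform density $\varphi$ on a ball of radius $r$ satisfies $J(t,\varphi)\leq\min\{1,dt/r\}\leq(dt/r)^\alpha$.

We turn to (H3). Fix $m\geq1$ and $g\in C_c^\infty(\R^d)$. The constants $C$ below may depend on $m$, and sums over $Z$ run over the cylinders of length $m$.

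Let $(W_j)$ be a family of walls as in the definition of $Y_m$. By compactness, they have open neighbourhoods $U_j$ such that no point belongs to more than $Y_m$ of them. Locally, $W_j$ lies in a graph of slope at most one over a hyperplane. Integrating along lines orthogonal to this hyperplane gives $\int_{W_j}|u|\leq2\int|\nabla u|$ for smooth $u$ with small support, the first integral being taken with respect to surface measure. A partition of unity supported in $U_j$ then yields
\[
\int_{W_j}|g|\leq2\int_{U_j}|\nabla g|+C\|g\|_1 .
\]
Each cylinder $Z$ has finite perimeter, and has density $1/2$ at each point of its reduced boundary $\partial^*Z$. Since the cylinders are disjoint, a point lies in at most two of these reduced boundaries. Hence
\begin{equation}
\label{eq:cut}
\sum_Z\Var(g\one_Z)\leq\Var g+\sum_Z\int_{\partial^*Z}|g|\leq(1+4Y_m)\Var g+C\|g\|_1 .
\end{equation}

Let $S_Z$ be the extension of $T^m_{|Z}$ to a neighbourhood of $\overline Z$ obtained by composing the maps $T_i$, and let $w_Z:=|\det DS_Z|^{-1}$. Then
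\[
\cL^m(g\one_X)=\sum_Z(g\one_Zw_Z)\circ S_Z^{-1}.
\]
The function $w_Z$ is positive and $\alpha$-H\"older near $\overline Z$. So there is $t_0\in(0,1]$ such that, for $t\leq t_0$, its mollification $w_{Z,t}$ at scale $t$ satisfies, near $\overline Z$,
\[
|w_{Z,t}-w_Z|\leq Ct^\alpha,\qquad|\nabla w_{Z,t}|\leq Ct^{\alpha-1},\qquad0\leq w_{Z,t}\leq2w_Z .
\]
Let $g_t:=\sum_Z(g\one_Zw_{Z,t})\circ S_Z^{-1}$. A change of variables, the chain rule and the bound $\|(DS_Z)^{-1}\|\leq\lambda^{-m}$ give
\begin{align*}
\|\cL^m(g\one_X)-g_t\|_1&\leq Ct^\alpha\|g\|_1,\\
\Var g_t&\leq2\lambda^{-m}\sum_Z\Var(g\one_Z)+Ct^{\alpha-1}\|g\|_1 .
\end{align*}
Set $\tau_m:=2(1+4Y_m)\lambda^{-m}$. Using $g_t$ as a competitor, together with~\eqref{eq:cut}, we obtain, for all $f\in L^1(X)$ and $t\leq t_0$,
\[
J(t,\cL^mf)\leq\|f-g\|_1+\tau_mt\Var g+Ct^\alpha\|g\|_1 .
\]
In the infimum defining $J(\tau_mt,f)$, one may assume that $\|g\|_1\leq2\|f\|_1$, since otherwise $g=0$ does better. Therefore
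\[
J(t,\cL^mf)\leq J(\tau_mt,f)+Ct^\alpha\|f\|_1 .
\]
This also holds for $t>t_0$, after increasing $C$. We conclude that
\begin{equation}
\label{eq:LYm}
\|\cL^mf\|\leq\tau_m^\alpha\|f\|+C\|f\|_1,\quad\forall f\in\cB .
\end{equation}
The case $m=1$ shows that $\cL$ is bounded on $\cB$. By~\eqref{eq:complexity}, $\tau_m<1$ for some $m$. Thus (H3) holds by Remark~\ref{rem:BV}, and Theorem~\ref{thm:density} applies.
\end{proof}

\subsection{Piecewise affine expanding maps}
\label{sec:affine}

For affine branches, no condition on the complexity is needed. We call $T$ a \emph{piecewise affine expanding map} if it satisfies Definition~\ref{def:pe} for some $\lambda>1$, where $X$ and the $X_i$ are bounded polyhedra and the $T_i$ are affine.

\begin{corollary}
\label{cor:affine}
Let $T$ be a piecewise affine expanding map, in any dimension. For small $\delta$, every Ulam density of a $(\delta,a)$-partition is within $C\delta\log(1/\delta)$ in $L^1$ of an invariant density of $T$. If $T$ has a unique invariant density $h$, then
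\[
\|f_\delta-h\|_1\leq C\delta\log(1/\delta).
\]
Moreover, Theorem~\ref{thm:spectrum} applies with $\cB=BV$ and $s=1$.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:affine}]
We use the inequality by which Tsujii~\cite{Tsujii} proves the existence of invariant densities. For every piecewise affine expanding map, there exist $m\geq1$, $\theta_0<1$ and $C>0$ such that
\[
\Var(\cL^mf)\leq\theta_0\Var f+C\|f\|_1,\quad\forall f\in BV .
\]
The proof of~\eqref{eq:LYm} did not use~\eqref{eq:complexity}, and the case $m=\alpha=1$ shows that $\cL$ is bounded on $BV$. By Remark~\ref{rem:BV}, Assumption~(H) holds with $s=1$. Theorems~\ref{thm:density} and~\ref{thm:spectrum} give the result.
\end{proof}

\subsection{Partitions with cells of different sizes}
\label{sec:graded}

Definition~\ref{def:partition} puts no constraint on the boundaries of the cells, and does not ask that they be connected. It does force them to have comparable sizes. The next result shows that it would not be enough to compare the inscribed ball of each cell with the diameter of that cell.

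\begin{proposition}
\label{prop:graded}
There exist a piecewise affine expanding map of $[-1,1]$ with a unique invariant density, a constant $a>0$, and a sequence of finite partitions with mesh tending to $0$, with the following properties. Each cell $A$ contains a ball of radius $a\operatorname{diam}A$. Each partition has a unique Ulam density, and these densities converge weakly to the Dirac mass at $0$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:graded}]
Let $\beta:=2^{1/4}$. Set $T(x):=\beta|x|$ for $|x|\leq1/\beta$, and let $T$ map each of the two remaining intervals affinely onto $[-1,1]$, up to endpoints. This is a piecewise affine expanding Markov map with an irreducible transition graph. So it has a unique invariant density, which is positive, and the corresponding measure is ergodic. A non-empty union of cells which is closed for the matrix~\eqref{eq:matrix} is forward invariant up to a null set, and hence has full measure. Thus this matrix is irreducible for every finite partition into cells of positive measure.

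Let $I_j:=(\beta^{-j-1},\beta^{-j}]$. For integers $1\leq n<\ell$, define the \emph{inner cells}
\[
A_j:=I_j\cup(-I_{j+4})\quad(n\leq j<\ell),\qquad A_\ell:=[-\beta^{-\ell-4},\beta^{-\ell}] .
\]
They partition $[-\beta^{-n-4},\beta^{-n}]$. We cut the rest of $[-1,1]$ into intervals of length at most $\beta^{-n}$, independently of $\ell$, and call them the \emph{outer cells}. Each cell contains an interval whose length is at least a fixed fraction of its diameter.

For $j\geq1$, we have $T(I_j)=I_{j-1}$, $T(-I_{j+4})=I_{j+3}$ and $|I_{j+4}|=|I_j|/2$. So, from $A_j$ with $j<\ell$, the chain moves to $A_{\min(j+3,\ell)}$ with probability $1/3$. With probability $2/3$ it moves to $A_{j-1}$, or to an outer cell if $j=n$. From $A_\ell$ it can only move to $A_\ell$ or $A_{\ell-1}$.

The random walk with steps $+3$ and $-1$, of probabilities $1/3$ and $2/3$, has positive drift. It therefore never goes below its starting point with some probability $p>0$. Hence, from any inner cell, the chain reaches $A_\ell$ before the outer cells with probability at least $p$. It then needs at least $\ell-n$ steps to leave the inner cells. So the mean exit time from the inner cells is at least $p(\ell-n)$, whatever the starting cell.

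On the other hand, the transition probabilities between outer cells do not depend on $\ell$. By irreducibility, the mean exit time from the outer cells is at most a finite constant $C_n$ independent of $\ell$.

In the stationary regime, the chain enters the two groups of cells equally often. The stationary mass of the outer cells is therefore at most $C_n/(p(\ell-n))$. We choose $\ell=\ell(n)$ so that this is at most $1/n$, and let $n\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP}
L.~Ambrosio, N.~Fusco and D.~Pallara.
\emph{Functions of Bounded Variation and Free Discontinuity Problems}.
Oxford University Press, 2000.

\bibitem{BlankKeller97}
M.~Blank and G.~Keller.
Stochastic stability versus localization in one-dimensional chaotic dynamical systems.
\emph{Nonlinearity} 10 (1997), 81--107.

\bibitem{BlankKeller98}
M.~Blank and G.~Keller.
Random perturbations of chaotic dynamical systems: stability of the spectrum.
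\emph{Nonlinearity} 11 (1998), 1351--1364.

\bibitem{BoseMurray}
C.~Bose and R.~Murray.
The exact rate of approximation in Ulam's method.
\emph{Discrete Contin. Dyn. Syst.} 7 (2001), 219--235.

\bibitem{BoyarskyLou}
A.~Boyarsky and Y.~S. Lou.
Approximating measures invariant under higher-dimensional chaotic transformations.
\emph{J. Approx. Theory} 65 (1991), 231--244.

\bibitem{Butterley}
O.~Butterley.
An alternative approach to generalised BV and the application to expanding interval maps.
\emph{Discrete Contin. Dyn. Syst.} 33 (2013), 3355--3363.

\bibitem{Buzzi}
J.~Buzzi.
No or infinitely many a.c.i.p. for piecewise expanding $C^r$ maps in higher dimensions.
\emph{Comm. Math. Phys.} 222 (2001), 495--501.

\bibitem{Cowieson2000}
W.~J. Cowieson.
Stochastic stability for piecewise expanding maps in $\R^d$.
\emph{Nonlinearity} 13 (2000), 1745--1760.

\bibitem{Cowieson2002}
W.~J. Cowieson.
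Absolutely continuous invariant measures for most piecewise smooth expanding maps.
\emph{Ergodic Theory Dynam. Systems} 22 (2002), 1061--1078.

\bibitem{DingZhou}
J.~Ding and A.~Zhou.
Finite approximations of Frobenius--Perron operators. A solution of Ulam's conjecture to multi-dimensional transformations.
\emph{Physica D} 92 (1996), 61--68.

\bibitem{Froyland}
G.~Froyland.
Finite approximation of Sinai--Bowen--Ruelle measures for Anosov systems in two dimensions.
\emph{Random Comput. Dynam.} 3 (1995), 251--263.

\bibitem{HairerMattingly}
M.~Hairer and J.~C. Mattingly.
Yet another look at Harris' ergodic theorem for Markov chains.
In \emph{Seminar on Stochastic Analysis, Random Fields and Applications VI}, Birkh\"auser, 2011, 109--117.

\bibitem{Hennion}
H.~Hennion.
Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens.
\emph{Proc. Amer. Math. Soc.} 118 (1993), 627--634.

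\bibitem{Kato}
T.~Kato.
\emph{Perturbation Theory for Linear Operators}.
Second edition, Springer, 1976.

\bibitem{Keller}
G.~Keller.
Stochastic stability in some chaotic dynamical systems.
\emph{Monatsh. Math.} 94 (1982), 313--333.

\bibitem{KellerLiverani}
G.~Keller and C.~Liverani.
Stability of the spectrum for transfer operators.
\emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)} 28 (1999), 141--152.

\bibitem{LasotaYorke}
A.~Lasota and J.~A. Yorke.
On the existence of invariant measures for piecewise monotonic transformations.
\emph{Trans. Amer. Math. Soc.} 186 (1973), 481--488.

\bibitem{Li}
T.-Y. Li.
Finite approximation for the Frobenius--Perron operator. A solution to Ulam's conjecture.
\emph{J. Approx. Theory} 17 (1976), 177--186.

\bibitem{Saussol}
B.~Saussol.
Absolutely continuous invariant measures for multidimensional expanding maps.
\emph{Israel J. Math.} 116 (2000), 223--248.

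\bibitem{Tsujii}
M.~Tsujii.
Absolutely continuous invariant measures for expanding piecewise linear maps.
\emph{Invent. Math.} 143 (2001), 349--373.

\bibitem{Ulam}
S.~M. Ulam.
\emph{A Collection of Mathematical Problems}.
Interscience, 1960.

\end{thebibliography}

\end{document}
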